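\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimnuc}{\dim_{\operatorname{nuc}}}
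\newcommand{\Her}{\operatorname{Her}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Finite nuclear dimension for simple crossed products]
{Finite nuclear dimension passes to simple crossed products by groups of finite Hirsch length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the permanence of finite nuclear dimension under crossed products. Let $B$ be a separable unital $C^*$-algebra of finite nuclear dimension. We prove that every simple nuclear reduced crossed product of $B$ by a countable group is $\CZ$-stable, unless $B$ is homogeneous. As an application, if $G$ is elementary amenable of finite Hirsch length, then every simple quotient of every twisted crossed product $B\rtimes G$ has nuclear dimension at most one. For $G=\Z$ this settles, for unital simple crossed products, a permanence problem going back to Winter and Zacharias. No Rokhlin or comparison property of the action is assumed, and $B$ need not be commutative, simple or $\CZ$-stable. It follows that all infinite-dimensional simple quotients of the group $C^*$-algebra of such a group $G$ are $\CZ$-stable. Examples from subshifts show that the hypotheses cannot be omitted.
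\end{abstract}
\maketitle

\section{Introduction}

Crossed products are among the main sources of simple nuclear $C^*$-algebras, and much of the recent work on them aims at one property, absorption of the Jiang--Su algebra $\CZ$. For an infinite-dimensional simple separable unital nuclear $C^*$-algebra, $\CZ$-stability is equivalent to finiteness of the nuclear dimension \cite{Wi2,CETWW}. Together with the UCT, it is the hypothesis under which such algebras are classified by $K$-theory and traces.

Nuclear dimension was introduced by Winter and Zacharias \cite{WZ}, who showed that its finiteness passes to quotients, hereditary subalgebras, extensions and tensor products. They left open what happens for crossed products, already by $\Z$; see \cite[Section 9]{WZ}. The case that matters for classification is the following.

\begin{ques}\label{ques}
Let a countable group $G$ act on a separable unital $C^*$-algebra $B$ of finite nuclear dimension, and suppose that $B\rtimes_r G$ is simple and nuclear. When does $B\rtimes_r G$ have finite nuclear dimension? Is this always so for $G=\Z$?
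\end{ques}

The known answers are of three kinds. First, $B$ may be commutative. Minimal homeomorphisms were treated by Toms and Winter \cite{TW}, and arbitrary actions of finitely generated virtually nilpotent groups by Hirshberg and Wu \cite{HW1,HW2}; see \cite{GGGKN,GL,LM} for results based on almost finiteness. Second, $B$ may be simple. After \cite{GGNV,SW} and much earlier work, this case was settled recently by OpenAI \cite{OA1} for amenable groups and by Gardella \cite{Ga} for amenable actions. Third, $B$ may be general, provided that the action has a Rokhlin type property. We refer to \cite{HWZ,SWZ} for finite Rokhlin dimension, and to \cite{ELNW} for a weak Rokhlin property combined with comparison. To our knowledge, Question \ref{ques} has remained open even when $G=\Z$ and $B$ is an AF algebra.

The difficulty is that simplicity of the crossed product says little about $B$. The algebra $B$ can have the compact operators as a subquotient (Example \ref{eg: subshift}). In that case it is not $\CZ$-stable, so no theorem on equivariant $\CZ$-absorption can apply to it. Nor is there any given supply of Rokhlin towers.

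Our approach has a parallel in the work of Li and Ma \cite{LM} on non-free actions. They do not build towers for the acting group directly. They write the group as an extension, let the locally finite kernel provide finite building blocks, and carry these through the quotient up to an error that is small in measure. Comparison is a separate, final step. (Extensions were used for free actions in \cite{KN,Na}.) Our proof has a similar outline, with the algebra $B$ in the role of the kernel, and with matrix cones in $B$ in the role of towers. Since no orbit space is formed, the separation and freeness hypotheses of \cite{LM} are not needed. The blocks in $B$ also turn out to provide the comparison. This gives our first result.

\begin{customthm}{A}[Corollary \ref{cor: A}]\label{thm: A}
Let $B$ be a separable unital $C^*$-algebra of finite nuclear dimension, and let $G$ be a countable group.
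\begin{enumerate}[label=(\roman*)]
\item Suppose that $B$ has no finite-dimensional representations and that $G$ is amenable. Then every simple quotient of every twisted crossed product $B\rtimes G$ is $\CZ$-stable.
\item Suppose that $B$ is not homogeneous. Then every simple nuclear reduced crossed product $B\rtimes_r G$ is $\CZ$-stable.
\end{enumerate}
\end{customthm}

Thus Question \ref{ques} can have a negative answer only if $B$ is a bundle of matrix algebras. The proof uses two recent theorems. One is the character criterion for $\CZ$-stability \cite{OA2}. The other is Gardella's construction of invariant matrix algebras in tracial central sequence algebras \cite{Ga}, which builds on \cite{OA1}. We apply both to an auxiliary $\CZ$-stable algebra inside the tracial ultrapower of $B$.

If $B$ is homogeneous, we absorb successive normal subgroups of $G$ into the coefficient algebra, until the finite-dimensional representations disappear and Theorem \ref{thm: A} applies. This works for a class of groups containing the locally finite-by-virtually $\Z$ groups of \cite{LM}, and it answers Question \ref{ques} completely for that class.

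\begin{customthm}{B}[Corollary \ref{cor: B}]\label{thm: B}
Let $G$ be a countable elementary amenable group of finite Hirsch length, and let $B$ be a separable unital $C^*$-algebra of finite nuclear dimension. Then every simple quotient of every twisted crossed product $B\rtimes G$ is either a matrix algebra or $\CZ$-stable. In particular, it has nuclear dimension at most one.
\end{customthm}

Theorem \ref{thm: B} has content even for $B=\C$. Group $C^*$-algebras are known to have finite nuclear dimension for finitely generated nilpotent groups \cite{EM}, and for virtually polycyclic groups and certain wreath products \cite{EW}. Eckhardt and Wu conjecture in \cite{EW} that the relevant condition is finite Hirsch length. The second part of the next theorem confirms, for all elementary amenable groups of finite Hirsch length, what this predicts for simple quotients.

\begin{customthm}{C}[Corollary \ref{cor: C}]\label{thm: C}
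\begin{enumerate}[label=(\roman*)]
\item Let $\alpha$ be an automorphism of a separable unital $C^*$-algebra $B$ of finite nuclear dimension. If $B\rtimes_\alpha\Z$ is simple, then it is $\CZ$-stable. If in addition $B$ satisfies the UCT, then $B\rtimes_\alpha \Z$ is classified by its Elliott invariant.
\item Let $G$ be a countable elementary amenable group of finite Hirsch length and let $\sigma\in Z^2(G,\T)$. Then every infinite-dimensional simple quotient of $C^*(G,\sigma)$ is $\CZ$-stable and has nuclear dimension at most one.
\end{enumerate}
\end{customthm}

Section \ref{sec4} contains examples, including one showing that Theorem \ref{thm: B} fails for a metabelian group of infinite Hirsch length. Simplicity is used in an essential way in our proofs, and we leave the non-simple case open. We expect the same answer there.

\begin{conj}
Finite nuclear dimension passes to all twisted crossed products by countable elementary amenable groups of finite Hirsch length.
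\end{conj}

\section{Preliminaries}\label{sec2}

In this section we fix notation and state the results that we quote. Groups are countable and discrete, and representations are nonzero. We write $T(B)$ for the tracial states of $B$, and $\Her(b)=\overline{bBb}$. Cuntz subequivalence is denoted by $\precsim$ and Cuntz classes by $[\,\cdot\,]$, and $d_\tau(b)=\lim_n\tau(b^{1/n})$. A $C^*$-algebra is \emph{homogeneous} if all its irreducible representations have the same finite dimension.

\begin{defn}\label{defn: ext}
A unital inclusion $B\subset C$ of separable $C^*$-algebras is a \emph{$G$-extension} if $C$ is generated by $B$ and unitaries $u_g$, $g\in G$, such that
\[u_1=1,\qquad u_gBu_g^*=B,\qquad u_gu_hu_{gh}^*\in B\qquad(g,h\in G).\]
We write $\alpha_g=\Ad(u_g)|_B$. The extension is \emph{amenable} if either $G$ is amenable, or $g\mapsto u_g$ is a homomorphism and $\alpha$ is an amenable action.
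\end{defn}

Every quotient of a twisted crossed product $B\rtimes G$ is a $G$-extension of the image of $B$. Conversely, every $G$-extension of $B$ is a quotient of a full twisted crossed product.

\begin{rmk}\label{rmk: amenable}
An action $\alpha$ on a separable unital $C^*$-algebra $B$ is amenable if and only if there are finitely supported unit vectors $\xi_n\in\ell^2(G,B)$ with $\langle\xi_n,\xi_n\rangle\to1$ which asymptotically commute with $B$ and are asymptotically fixed by the diagonal action \cite{OS}. Amenability passes to subgroups and to equivariant quotients. If $B$ is nuclear, then $\alpha$ is amenable exactly when $B\rtimes_rG$ is nuclear, and the full and reduced crossed products then agree \cite{AD}. Consequently, amenable extensions of nuclear $C^*$-algebras are nuclear.
\end{rmk}

We will freely use the structure of completely positive contractive (c.p.c.) order zero maps \cite{WZ0}. Such a map on a unital algebra has the form $\varphi=\varphi(1)\pi$, where $\pi$ is a $*$-homomorphism into the bidual commuting with $\varphi(1)$. Functional calculus is defined by $f(\varphi)=f(\varphi(1))\pi$. Order zero maps on finite-dimensional algebras lift from quotients.

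\begin{thm}\label{thm: dimnuc}
Let $D$ be a separable $C^*$-algebra.
\begin{enumerate}[label=(\roman*)]
\item \cite[Section 2]{WZ} A bound on the nuclear dimension passes to quotients, hereditary subalgebras, stabilizations and inductive limits.
\item \cite[Proposition 3.2]{WZ} If $\dimnuc D\le m$, then there are finite-dimensional algebras $F_n=\bigoplus_{i=0}^mF_n^{i}$, c.p.c.\ maps $\psi_n=\bigoplus_i\psi^i_n\colon D\to F_n$ and c.p.c.\ order zero maps $\varphi_n^i\colon F^i_n\to D$ such that $\sum_i\varphi^i_n\psi^i_n\to\mathrm{id}$ pointwise. One may arrange that the $\psi_n$ induce an order zero map into $\prod F_n/\bigoplus F_n$.
\item \cite[Theorem 5.4]{WZ} If $D$ is simple and unital, has finite nuclear dimension and has no tracial state, then it is purely infinite.
\item \cite{Wi1,WZ} If $D$ is subhomogeneous, then $\dimnuc D\le\max_r\dim\Prim_r(D)$, where $\Prim_r(D)$ is the space of kernels of $r$-dimensional irreducible representations. Equality holds if $D$ is homogeneous.
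\item \cite{Ro} Suppose that $\dimnuc D\le m$. If Cuntz classes $x,y$ satisfy $(k+1)x\le ky$ for some $k$, then $x\le(m+1)y$.
\end{enumerate}
\end{thm}

We use (v) in the following form, in which $T(B)$ may be empty.

\begin{lem}\label{lem: m-comparison}
Let $B$ be separable and unital with $\dimnuc B\le m$. Let $e,f\in B_+$ with $f$ full. If $d_\tau(e)<d_\tau(f)$ for all $\tau\in T(B)$, then $[e]\le(m+1)[f]$.
\end{lem}
\begin{proof}
Let $\eta>0$, and let $d$ be a normalized dimension function on $B$. Since $B$ is exact, the lower semicontinuous regularization of $d$ is $d_\tau$ for some $\tau\in T(B)$ \cite{BH,Ha}. Hence $d((e-\eta)_+)\le d_\tau(e)<d_\tau(f)\le d(f)$. As $f$ is full, \cite[Proposition 2.1]{OPR} gives $k$ with $(k+1)[(e-\eta)_+]\le k[f]$. Apply Theorem \ref{thm: dimnuc}(v) and let $\eta\to0$.
\end{proof}

For homogeneous coefficient algebras we need the following qualitative form of the estimates of Hirshberg and Wu. It is also the main tool in \cite{EW}.

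\begin{thm}[\cite{HW2}]\label{thm: HW}
Let $\Lambda$ be a finitely generated virtually nilpotent group acting on a compact metrizable space $X$ of finite covering dimension. Let $A$ be a separable $C(X)$-algebra with a compatible action of $\Lambda$. Suppose that $\dimnuc(A_x\rtimes H)\le s$ for every $x\in X$ and every subgroup $H$ of the stabilizer of $x$. Then $\dimnuc(A\rtimes\Lambda)$ is bounded by a finite number depending only on $\Lambda$, $\dim X$ and $s$.
\end{thm}

Fix a free ultrafilter $\omega$, and let $B_\omega$ be the norm ultrapower of $B$. If $B$ is unital and $T(B)\ne\emptyset$, we put
\[\|x\|_{2}=\sup_{\tau\in T(B)}\tau(x^*x)^{1/2},\qquad J_B=\{(x_n)\in B_\omega:\lim_\omega\|x_n\|_2=0\},\]
and $B^\omega=B_\omega/J_B$. The number $\lim_\omega\|x_n\|_2$ is the supremum of the $2$-seminorms of $(x_n)$ over the \emph{limit traces} $(x_n)\mapsto\lim_\omega\tau_n(x_n)$. In a $G$-extension the automorphisms $\alpha_g$ act coordinatewise. They define genuine actions of $G$ on $B_\omega\cap B'$ and on $B^\omega\cap B'$. The fixed point algebra of the first action is $B_\omega\cap C'$.

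\begin{rmk}\label{rmk: reindex}
We use two standard reindexing facts.
\begin{enumerate}[label=(\roman*)]
\item Consider countably many conditions on contractions in an ultrapower, each expressed by the norm or by $\|\cdot\|_2$. If every finite subfamily can be satisfied with arbitrarily small error, then all of them can be satisfied exactly. This is Kirchberg's $\eps$-test \cite[Lemma 3.1]{KR}.
\item If $D\subset B^\omega\cap B'$ is a separable unital invariant subalgebra, then there are unital equivariant $*$-homomorphisms $\iota_1,\iota_2,\ldots\colon D\to B^\omega\cap B'$ with commuting ranges. They are obtained one at a time. Representing sequences of $D$ are asymptotically central, so in the $n$-th coordinate one can use terms that almost commute with the $n$-th coordinates of finitely many elements chosen earlier.
\end{enumerate}
\end{rmk}

We finish with the results on $\CZ$-stability that will be needed.

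\begin{thm}[\cite{OA2}]\label{thm: characters}
A nonzero separable unital $C^*$-algebra $P$ is $\CZ$-stable if and only if $P_\omega\cap P'$ has no characters.
\end{thm}

\begin{thm}\label{thm: equivariant}
Let $P$ be a separable unital $C^*$-algebra.
\begin{enumerate}[label=(\roman*)]
\item \cite{Ga} Suppose that $P$ is $\CZ$-stable and $T(P)\ne\emptyset$, and let $\alpha$ be an amenable action on $P$. Then for every $n$ there is a unital $*$-homomorphism $M_n\to(P^\omega\cap P')^\alpha$.
\item \cite{Sz1,Ga} Suppose that $P$ is a Kirchberg algebra. Let $\alpha$ be either a cocycle action of an amenable group or an amenable action. Then $(P_\omega\cap P')^\alpha$ contains a unital copy of $\CZ$.
\end{enumerate}
\end{thm}

In (i), the algebra $P$ need not be simple or nuclear, and the result is proved in \cite{Ga} for the larger class of tracially amenable actions. Part (ii) is the central sequence form of equivariant $\mathcal O_\infty$- or $\CZ$-absorption; see \cite{Sz2}.

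\begin{thm}\label{thm: HO}
Let $C\neq\C$ be simple, separable, unital and nuclear.
\begin{enumerate}[label=(\roman*)]
\item \cite[Theorem 4.1]{HO} Suppose that for every $n$ and every nonzero $a\in C_+$ there are c.p.c.\ order zero maps $\psi\colon M_n\to C$ with $1-\psi(1)\precsim a$ which commute arbitrarily well with any given finite subset of $C$. Then $C$ is $\CZ$-stable.
\item \cite{CETWW} If $C$ is $\CZ$-stable, then $\dimnuc C\le1$.
\end{enumerate}
\end{thm}

\section{Divisibility in trace and $\CZ$-stability}\label{sec3}

In this section we prove the theorems stated in the introduction. We begin with a dichotomy for the coefficient algebra.

\begin{lem}\label{lem: dichotomy}
Let $B\subset C$ be a $G$-extension with $C$ simple. Then the only ideals of $B$ invariant under all $\alpha_g$ are $0$ and $B$. Moreover, $B$ is either homogeneous or has no finite-dimensional representations.
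\end{lem}
\begin{proof}
Let $I\ne0$ be an invariant ideal. The closed span of $\bigcup_gIu_g$ is an ideal of $C$, so it equals $C$. An approximate unit of $I$ therefore converges to $1$, and $I=B$.

Suppose that $B$ has a finite-dimensional representation, and let $k$ be the least dimension of such a representation. The intersection of the kernels of all $k$-dimensional representations is a proper invariant ideal, so it is zero. Thus $B$ embeds in a product of copies of $M_k$, and its irreducible representations have dimension at most $k$. By the choice of $k$, they all have dimension $k$.
\end{proof}

The next lemma supplies the building blocks. It is a version of the divisibility arguments of Winter \cite{Wi2} and of Robert and Tikuisis \cite{RT}, and we include the short proof.

\begin{lem}\label{lem: cones}
Let $I$ be a separable $C^*$-algebra with $\dimnuc I\le m$ and with no representation of dimension less than $k$. Let $c\in I$ be a positive contraction and $\eta>0$. Then there are c.p.c.\ order zero maps $\theta_1,\dots,\theta_{2m+2}\colon M_k\to I$ such that $\sum_j\theta_j(1)\ge c-\eta1$ in the unitization of $I$.
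\end{lem}
\begin{proof}
Take approximations as in Theorem \ref{thm: dimnuc}(ii). We claim that the part of $\psi_n(c)$ lying in matrix blocks of size less than $k$ tends to zero in norm. Otherwise, a limit of suitable blocks of $\psi_n$ along an ultrafilter would be a nonzero c.p.c.\ order zero map $I\to M_r$ with $r<k$. Its supporting $*$-homomorphism would be a representation of dimension less than $k$.

Let $p^i_n\in F^i_n$ be the sum of the units of the blocks of size at least $k$. By the claim, $\sum_i\varphi^i_n(p^i_n)\ge c-\eta1$ for large $n$. In a block $M_r$ with $r\ge k$, embed $M_k$ with multiplicity $\lfloor r/k\rfloor$, once in the upper left corner and once in the lower right corner. The two units have rank larger than $r/2$, so their sum dominates the unit of $M_r$. Summing over the blocks gives two $*$-homomorphisms $M_k\to F^i_n$ whose units add up to at least $p^i_n$. Compose these with $\varphi^i_n$, for $i=0,\dots,m$.
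\end{proof}

For a $C^*$-algebra $D$, let $I_k(D)$ be the intersection of the kernels of its representations of dimension less than $k$. Then $D/I_k(D)$ is subhomogeneous, and $I_k(D)$ has no representation of dimension less than $k$.

We now make the blocks central. As in \cite{RT}, we work in the corners of an approximating system. These corners may have characters, but traces do not detect them.

\begin{prop}\label{prop: no characters}
Let $B$ be separable and unital, with $\dimnuc B\le m$, with $T(B)\ne\emptyset$ and with no finite-dimensional representations. Then there are finitely many elements $z_j\in B^\omega\cap B'$ such that
\[z_j^2=0,\qquad\sum_j(z_j^*z_j+z_jz_j^*)\ge\frac1{m+1}.\]
\end{prop}
\begin{proof}
\emph{Step 1.} Let $\varphi=H\pi\colon F\to B$ be a c.p.c.\ order zero map, where $F$ is finite-dimensional and $H=\varphi(1)$. Let $L\ge2$ be an integer. We construct contractions $y_1,\dots,y_{4m+4}\in B$ and positive contractions $q,d\in B$ such that, for all $j$ and all contractions $x\in F$,
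\begin{equation}\label{eq: step1}
\begin{gathered}
y_j^2=0,\qquad\|[y_j,\varphi(x)]\|\le2/L,\qquad\|(1-q)\varphi(x)\|\le1/L,\\
\sum_j(y_j^*y_j+y_jy_j^*)\ge q-d-2/L,\qquad\sup_{\tau\in T(B)}\tau(d)\le1/L.
\end{gathered}
\end{equation}

For $l=1,\dots,L$ define $f_l(t)=\max(0,1-|Lt-l|)$ on $[0,1]$, and put $q=\sum_lf_l(H)$. Since $\sum_lf_l=1$ on $[1/L,1]$, the estimate for $q$ holds. For each matrix block $\beta$ of $F$, with matrix units $e^\beta_{st}$, put
\[c_{l,\beta}=f_l(H)\pi(e^\beta_{11})\in B,\qquad D_{l,\beta}=\Her(c_{l,\beta}),\qquad \kappa_{l,\beta}(x)=\sum_s\pi(e^\beta_{s1})\,x\,\pi(e^\beta_{1s}).\]
Then $\kappa_{l,\beta}\colon D_{l,\beta}\to\Her(f_l(H))$ is a $*$-homomorphism whose range commutes with $\pi(F)$, and $\sum_{l,\beta}\kappa_{l,\beta}(c_{l,\beta})=q$. If the parity of $l$ is fixed, then the ranges of the maps $\kappa_{l,\beta}$ are mutually orthogonal.

Fix $l$ and $\beta$, and write $c=c_{l,\beta}$, $D=D_{l,\beta}$ and $I=I_2(D)$. Let $\tau\in T(B)$, with GNS representation $\pi_\tau$. The finite von Neumann algebra $M=\pi_\tau(B)''$ has no type I summand, because such a summand would yield a finite-dimensional representation of $B$. The weak closure of $\pi_\tau(D)$ is a corner $pMp$. The weak closure of $\pi_\tau(I)$ is a direct summand of $pMp$, and the complementary summand is abelian because $D/I$ is. Hence the complementary summand is zero. So if $(v_n)$ is an increasing approximate unit of $I$, then $\tau(c-c^{1/2}v_nc^{1/2})$ decreases to $0$. By Dini's theorem the convergence is uniform on $T(B)$.

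The trace of $\kappa_{l,\beta}(x)$ is the trace of $x$ multiplied by the size of the block $\beta$. We can therefore choose $c'_{l,\beta}\in I_2(D_{l,\beta})$ with $0\le c'_{l,\beta}\le c_{l,\beta}$ such that
\[d=\sum_{l,\beta}\kappa_{l,\beta}(c_{l,\beta}-c'_{l,\beta})\]
has trace at most $1/L$ for every $\tau\in T(B)$. Note that $0\le d\le q\le 1$.

Apply Lemma \ref{lem: cones} to $c'_{l,\beta}\in I_2(D_{l,\beta})$ with $k=2$ and $\eta=1/L$. For the resulting maps $\theta_j$, put $x_{l,\beta,j}=\theta_j^{1/2}(e_{12})$, where $j\le2m+2$. These are contractions of square zero, and
\[\sum_j(x_{l,\beta,j}^*x_{l,\beta,j}+x_{l,\beta,j}x_{l,\beta,j}^*)\ge c'_{l,\beta}-1/L.\]
The elements $y_1,\dots,y_{4m+4}$ are defined to be the orthogonal sums
\[\sum_{l\text{ even},\,\beta}\kappa_{l,\beta}(x_{l,\beta,j})\qquad\text{and}\qquad\sum_{l\text{ odd},\,\beta}\kappa_{l,\beta}(x_{l,\beta,j})\qquad(j\le 2m+2).\]
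They are contractions of square zero and satisfy the lower bound in \eqref{eq: step1}. Each of them commutes with $\pi(F)$. Each is also block diagonal with respect to the support projections of the elements $f_l(H)$ of one parity, and on the $l$-th of these projections $H$ differs from the scalar $l/L$ by at most $1/L$. Thus $\|[y_j,H]\|\le2/L$, which completes the proof of \eqref{eq: step1}.

\emph{Step 2.} Take approximations for $B$ as in Theorem \ref{thm: dimnuc}(ii). The maps $\Phi_i=(\varphi^i_n\psi^i_n)_n\colon B\to B_\omega$ are completely positive, and their sum is the inclusion of $B$. By Arveson's Radon--Nikodym theorem, $h_i=\Phi_i(1)$ commutes with $B$ and $\Phi_i(b)=h_ib$. Moreover $\sum_ih_i=1$. We regard these elements in $B^\omega$.

Apply Step 1 to $\varphi^i_n$ with $L=n+1$, and pass to $B^\omega$. We obtain elements $y_{i,j}\in B^\omega$ of square zero that commute with $h_iB$ and satisfy
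\[h_i\sum_j(y_{i,j}^*y_{i,j}+y_{i,j}y_{i,j}^*)\,h_i\ge h_i^2.\]
Put $z_{i,j}=h_iy_{i,j}$. Then $z_{i,j}^2=0$, and for $b\in B$ we have
\[z_{i,j}b=y_{i,j}h_ib=h_iby_{i,j}=bz_{i,j}.\]
Finally, operator convexity of the square gives
\[\sum_{i,j}(z_{i,j}^*z_{i,j}+z_{i,j}z_{i,j}^*)\ge\sum_{i=0}^mh_i^2\ge\frac1{m+1}.\qedhere\]
\end{proof}

We next carry the blocks through the extension, up to an error that is small in trace. This is our counterpart of the step in which Li and Ma obtain almost finiteness in measure \cite[Section 3]{LM}.

\begin{prop}\label{prop: tracial}
Let $B\subset C$ be an amenable $G$-extension, with $B$ as in Proposition \ref{prop: no characters}. Then for every $n$ there is a c.p.c.\ order zero map $\psi\colon M_n\to B_\omega\cap C'$ of norm one with $1-\psi(1)\in J_B$.
\end{prop}
\begin{proof}
Let $D\subset B^\omega\cap B'$ be a separable unital invariant subalgebra containing the elements $z_j$ of Proposition \ref{prop: no characters}. Choose $\iota_1,\iota_2,\ldots$ as in Remark \ref{rmk: reindex}(ii). Define $P\subset B^\omega$ by
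\[P=\begin{cases}C^*(\iota_1(D),\iota_2(D),\ldots)&\text{if $G$ is amenable},\\ C^*(B,\iota_1(D),\iota_2(D),\ldots)&\text{otherwise}.\end{cases}\]
In both cases $\alpha$ is a genuine amenable action on $P$. In the second case this holds because the vectors of Remark \ref{rmk: amenable} for $B$ commute with every $\iota_i(D)$.

For each $j$, the sequence $(\iota_i(z_j))_i$ is asymptotically central in $P$ in norm. So $P_\omega\cap P'$ contains elements satisfying the relations of Proposition \ref{prop: no characters}. A character vanishes on elements of square zero, so $P_\omega\cap P'$ has no characters. By Theorem \ref{thm: characters}, $P$ is $\CZ$-stable. The limit traces of $B^\omega$ restrict to tracial states on $P$, and hence Theorem \ref{thm: equivariant}(i) applies.

We obtain contractions $e_{st}\in P$, $1\le s,t\le n$, which approximately satisfy the relations of a unital system of matrix units, approximately commute with any given finite subset of $P$, and are approximately fixed by any given finite subset of $G$. The errors are arbitrarily small in $2$-norm, uniformly over $T(P)$, and so uniformly over the limit traces of $B^\omega$. In the first case $P$ commutes with $B$, and in the second case $P$ contains $B$. Thus Remark \ref{rmk: reindex}(i) gives a unital $*$-homomorphism $M_n\to(B^\omega\cap B')^\alpha$.

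Lift it to a c.p.c.\ order zero map $\psi_0\colon M_n\to B_\omega$. Let $S\subset B_\omega$ be a separable subalgebra containing $B$ and $\psi_0(M_n)$, with $\alpha_g(S)=S$ for all $g$. The ideal $S\cap J_B$ has an approximate unit which is quasicentral in $S$ and asymptotically fixed by each $\alpha_g$ \cite[Lemma 1.4]{Kas}. By Remark \ref{rmk: reindex}(i), there is a positive contraction $v\in J_B\cap S'$ which is fixed by each $\alpha_g$ and acts as a unit on $S\cap J_B$.

Put $\psi=(1-v)\psi_0$, which is a c.p.c.\ order zero map. For $x\in M_n$ and $b\in B$, the elements $[\psi_0(x),b]$ and $\alpha_g(\psi_0(x))-\psi_0(x)$ lie in $S\cap J_B$, so they are annihilated by $1-v$. Hence $\psi$ commutes with $B$ and with every $u_g$. Since $\psi$ lifts a unital $*$-homomorphism, it has norm one and $1-\psi(1)\in J_B$.
\end{proof}

When $B$ has no traces, we only need the cone to be nonzero. It can then be found over a single orbit of maximal ideals.

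\begin{prop}\label{prop: traceless}
Let $B\subset C$ be an amenable $G$-extension. Suppose that $B$ has finite nuclear dimension and $T(B)=\emptyset$. Then for every $n\geq 2$ there is a c.p.c.\ order zero map $M_n\to B_\omega\cap C'$ of norm one.
\end{prop}
\begin{proof}
Let $\fm$ be a maximal ideal of $B$. The set $H=\{g\in G:\alpha_g(\fm)=\fm\}$ is a subgroup, and $R=B/\fm$ is a Kirchberg algebra by Theorem \ref{thm: dimnuc}(iii). By Theorem \ref{thm: equivariant}(ii), there is a unital copy of $\CZ$ in $(R_\omega\cap R')^H$.

Let $\mathsf s$ be the standard polynomial in $2n-2$ variables. It vanishes on $M_r$ for $r<n$, but not on $\CZ$. Hence there is $\gamma>0$ with the following property. There are tuples $y=(y_1,\dots,y_{2n-2})$ of contractions in $R$ with $\|\mathsf s(y)\|>\gamma$ which are as close as we wish to being central and $H$-invariant, on any given finite subsets of $R$ and $H$.

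Fix a finite set $\mathcal F\subset B$, a finite symmetric set $K\subset G$ and $\eps>0$. Write $R^{**}=pB^{**}$, with $p$ a central projection. Choose a representative $g_x$ for each coset $x\in G/H$, with $g_H=1$. Distinct maximal ideals have sum $B$, so the central projections $\alpha_{g_x}(p)$ are mutually orthogonal. Let $\operatorname{dist}$ be the distance in the Schreier graph of $G/H$ with respect to $K$, and set $f(x)=\max(0,1-\eps\operatorname{dist}(x,H))$. Then $f$ has finite support, $f(H)=1$, and $|f(sx)-f(x)|\le\eps$ for $s\in K$. Define contractions
\[z_l=\sum_{x\in G/H}f(x)\,\alpha_{g_x}(y_l)\in B^{**}.\]
We have $p\,\mathsf s(z)=\mathsf s(y)$, so $\|\mathsf s(z)\|>\gamma$. For $s\in K$ and $x\in G/H$, write $sg_x=g_{sx}h$ with $h\in H$. Then $\alpha_s\alpha_{g_x}=\Ad(w)\alpha_{g_{sx}}\alpha_h$ for a unitary $w\in B$. Only finitely many $x$, $h$ and $w$ are relevant, and they do not depend on $y$. So $y$ can be chosen in such a way that
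\begin{equation}\label{eq: bidual}
\|[z_l,b]\|<2\eps\quad(b\in\mathcal F),\qquad\|\alpha_s(z_l)-z_l\|<2\eps\quad(s\in K).
\end{equation}

We now replace each $z_l$ by an element of $B$. Consider the bounded linear map
\[\Theta\colon B\to B^{\mathcal F}\oplus B^K,\qquad\Theta(z)=\bigl(([z,b])_{b\in\mathcal F},\,(\alpha_s(z)-z)_{s\in K}\bigr).\]
By Kaplansky's density theorem, there are contractions $a_\lambda\in B$ converging strong$^*$ to $z_l$, and elements $w_\lambda\in B^{\mathcal F}\oplus B^K$ of norm at most $\|\Theta^{**}(z_l)\|<2\eps$ converging weak$^*$ to $\Theta^{**}(z_l)$. Then $\Theta(a_\lambda)-w_\lambda\to0$ weakly. Passing to convex combinations of tails, we may assume that this convergence is in norm. So $z_l$ is a strong$^*$ limit of contractions in $B$ that satisfy \eqref{eq: bidual}. The norm is strongly lower semicontinuous, so there is a tuple $z'$ of such contractions with $\|\mathsf s(z')\|>\gamma$.

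Letting $\mathcal F$, $K$ and $\eps$ vary, we see that $\mathsf s$ does not vanish on $B_\omega\cap C'$. This algebra therefore has an irreducible representation of dimension at least $n$. By Glimm's lemma it receives a nonzero c.p.c.\ order zero map from $M_n$, which we rescale to have norm one.
\end{proof}

We turn to comparison. An element of $C$ need not be close to $B$, and there is no conditional expectation onto $B$ in general. Nevertheless, the cones above allow us to move into $B$, and the blocks of $B$ then do the work usually done by dynamical comparison.

\begin{prop}\label{prop: comparison}
Let $B\subset C$ be an amenable $G$-extension with $C$ simple. Suppose that $\dimnuc B\le m$ and that $B$ has no finite-dimensional representations. Then for every nonzero $a\in C_+$ there is $\delta>0$ such that every $e\in B_+$ with $d_\tau(e)<\delta$ for all $\tau\in T(B)$ satisfies $e\precsim a$ in $C$.
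\end{prop}
\begin{proof}
Put $N=2m+2$. We first find a nonzero $b\in B_+$ with
\begin{equation}\label{eq: b}
N[b]\le[a]\quad\text{in }C.
\end{equation}
Since $C$ is simple and unital, there are $x_1,\dots,x_r\in C$ with $\sum_jx_j^*ax_j=1$. By Proposition \ref{prop: tracial} or Proposition \ref{prop: traceless}, there is a c.p.c.\ order zero map $\psi\colon M_{Nr}\to B_\omega\cap C'$ of norm one. Index the rows of $M_{Nr}$ by pairs $(i,j)$ with $i\le N$ and $j\le r$, and let $o$ be one of these indices. Put $v_i=\sum_jx_j\psi(e_{(i,j),o})\in C_\omega$. As $\psi$ has order zero and commutes with $C$,
\[v_i^*av_{i'}=\delta_{ii'}\sum_jx_j^*ax_j\,\psi(e_{oo})^2=\delta_{ii'}\,\psi(e_{oo})^2.\]
Passing to representing sequences, we find $b_0\in B_+$ with $\|b_0\|>1/2$ and a row $v$ over $C$ with $\|v^*av-b_0\otimes1_N\|<1/2$. Then $b=(b_0-1/2)_+$ satisfies \eqref{eq: b}.

By Lemma \ref{lem: dichotomy}, there is a finite set $S\subset G$ such that $\sum_{g\in S}\alpha_g(b)$ is full in $B$. Put
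\[k=(m+1)|S|,\qquad I=I_k(\Her(b))\subset B.\]
We claim that the subalgebras $\alpha_g(I)$, $g\in S$, generate $B$ as an ideal. Note that $S$ is the set chosen before $k$. Let $\fm$ be a maximal ideal of $B$, and choose $g\in S$ with $\alpha_g(b)\notin\fm$. The algebra $B/\alpha_g^{-1}(\fm)$ is simple, unital and infinite-dimensional. The image of $\Her(b)$ in it is a nonzero hereditary subalgebra, and so is not subhomogeneous. Since $\Her(b)/I$ is subhomogeneous, the image of $I$ is nonzero. Thus $\alpha_g(I)\not\subset\fm$, which proves the claim.

Let $c$ be a strictly positive contraction in $I$. By the claim, there is $\eta>0$ such that $\sum_{g\in S}\alpha_g((c-\eta)_+)$ is full in $B$. Lemma \ref{lem: cones} gives c.p.c.\ order zero maps $\theta_1,\dots,\theta_N\colon M_k\to I$ with $\sum_j\theta_j(1)\ge c-\eta$. Define
\[f=\sum_{g\in S}\sum_{j=1}^N\alpha_g(\theta_j(e_{11}))\in B_+.\]
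In a quotient of $B$ in which $f$ vanishes, every $\alpha_g(\theta_j(1))$ with $g\in S$ vanishes, and hence so does $\alpha_g((c-\eta)_+)$. Such a quotient is zero, so $f$ is full in $B$. On the other hand, each $\alpha_g$ is inner in $C$. In the Cuntz semigroup of $C$ we therefore have
\[(m+1)[f]\le k\sum_{j=1}^N[\theta_j(e_{11})]=\sum_{j=1}^N[\theta_j(1)]\le N[b]\le[a].\]

Since $f$ is full and $T(B)$ is compact, there is $\delta>0$ with $d_\tau(f)\ge\delta$ for all $\tau\in T(B)$. If $e$ is as in the statement, then Lemma \ref{lem: m-comparison} gives $[e]\le(m+1)[f]$ in $B$. Hence $e\precsim a$ in $C$.
\end{proof}

Combining the two steps gives the main technical result.

\begin{thm}\label{thm: main}
Let $B\subset C$ be an amenable $G$-extension with $C$ simple. If $B$ has finite nuclear dimension and is not homogeneous, then $C$ is $\CZ$-stable.
\end{thm}
\begin{proof}
The algebra $C$ is nuclear by Remark \ref{rmk: amenable}, and $B$ has no finite-dimensional representations by Lemma \ref{lem: dichotomy}. If $T(B)=\emptyset$, then Proposition \ref{prop: comparison} gives $1\precsim a$ for every nonzero $a\in C_+$. So $C$ is a Kirchberg algebra, and it is $\CZ$-stable by Kirchberg's $\mathcal O_\infty$-absorption theorem.

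Suppose that $T(B)\ne\emptyset$. Fix $n$ and a nonzero $a\in C_+$, and take $\delta$ from Proposition \ref{prop: comparison}. Lift the map $\psi$ of Proposition \ref{prop: tracial} to c.p.c.\ order zero maps $\psi_i\colon M_n\to B$. Put $\psi_i'=\rho(\psi_i)$, where $\rho(t)=\min(2t,1)$. The sequence $(\psi'_i)$ represents $\rho(\psi)$, so it asymptotically commutes with $C$ along $\omega$. Since $1-\psi'_i(1)=(1-2\psi_i(1))_+$, we have
\[\sup_{\tau\in T(B)}d_\tau(1-\psi_i'(1))\le2\sup_{\tau\in T(B)}\tau(1-\psi_i(1)),\]
and the right-hand side tends to $0$ along $\omega$. Hence $1-\psi'_i(1)\precsim a$ for $\omega$-almost all $i$. Now apply Theorem \ref{thm: HO}(i).
\end{proof}

\begin{cor}\label{cor: A}
Let $B$ be separable and unital, of finite nuclear dimension.
\begin{enumerate}[label=(\roman*)]
\item If $B$ has no finite-dimensional representations and $G$ is amenable, then every simple quotient of every twisted crossed product $B\rtimes G$ is $\CZ$-stable.
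\item If $B$ is not homogeneous, then every simple nuclear reduced crossed product $B\rtimes_rG$ is $\CZ$-stable.
\end{enumerate}
\end{cor}
\begin{proof}
In (i), the image of $B$ in the quotient has finite nuclear dimension and no finite-dimensional representations. In (ii), the action is amenable by Remark \ref{rmk: amenable}. In both cases Theorem \ref{thm: main} applies.
\end{proof}

We now consider homogeneous coefficient algebras. One layer of the group can be absorbed into such an algebra without losing finite nuclear dimension.

\begin{lem}\label{lem: layer}
Let $B\subset B_1$ be a $\Lambda$-extension, where $B$ is homogeneous and has finite nuclear dimension. If $\Lambda$ is locally finite or is a subgroup of $\Q^d$, then $B_1$ has finite nuclear dimension.
\end{lem}
\begin{proof}
Let $X$ be the spectrum of $B$. It is compact and metrizable, and it has finite dimension by Theorem \ref{thm: dimnuc}(iv). The group $\Lambda$ acts on the center $C(X)$ of $B$. For a finitely generated subgroup $\Lambda_0\le\Lambda$, let $E$ be the algebra generated by $B$ and the unitaries $u_g$, $g\in\Lambda_0$. The algebra $B_1$ is the inductive limit of these algebras, so it suffices to bound $\dimnuc E$ independently of $\Lambda_0$.

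Suppose that $\Lambda_0$ is finite. Then $E$ contains $C(X/\Lambda_0)$ in its center, and its fibers over $X/\Lambda_0$ are finite-dimensional, of bounded dimension. So $E$ is subhomogeneous. Each $\Prim_r(E)$ is a second countable locally compact Hausdorff space with a continuous finite-to-one map to $X/\Lambda_0$. Such a map does not lower dimension, by Hurewicz's theorem on compact subsets and the countable sum theorem. Also $\dim(X/\Lambda_0)=\dim X$, because the orbit map is open and finite-to-one. By Theorem \ref{thm: dimnuc}(iv), $\dimnuc E\le\dim X$.

Suppose that $\Lambda_0\cong\Z^e$ with $e\le d$. By the Packer--Raeburn stabilization theorem \cite{PR}, $E\otimes\K$ is a quotient of $(B\otimes\K)\rtimes\Lambda_0$ for a genuine action which induces the given action on $X$. The fibers of the $C(X)$-algebra $B\otimes\K$ are copies of $\K$. If $H\le\Lambda_0$ fixes a point of $X$, then the crossed product of the corresponding fiber by $H$ is $\K\otimes C^*(H,\sigma)$ for a scalar cocycle $\sigma$. The algebra $C^*(H,\sigma)$ is a quotient of the group $C^*$-algebra of the free two-step nilpotent group on $d$ generators, which has finite nuclear dimension \cite{EM}. Theorem \ref{thm: HW} now bounds $\dimnuc E$ in terms of $d$ and $\dim X$.
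\end{proof}

\begin{thm}\label{thm: extension}
Let
\[1\longrightarrow N\longrightarrow G\longrightarrow H\longrightarrow1\]
be an extension in which $H$ is amenable and $N$ is elementary amenable of finite Hirsch length. Let $B\subset C$ be a $G$-extension such that $C$ is simple and $B$ has finite nuclear dimension. If the algebra generated by $B$ and $\{u_g:g\in N\}$ is not homogeneous, then $C$ is $\CZ$-stable.
\end{thm}
\begin{proof}
By the theorem of Hillman and Linnell \cite{HL}, the quotient of $N$ by its largest locally finite normal subgroup is virtually solvable. Take the largest solvable normal subgroup of this quotient and its derived series. Refine the series by the torsion subgroups of its abelian factors. We obtain characteristic subgroups
\[1=N_0\le N_1\le\dots\le N_r=N\]
such that each $N_j/N_{j-1}$ is locally finite or torsion-free abelian of finite rank. All the $N_j$ are normal in $G$.

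Let $B_j$ be generated by $B$ and $\{u_g:g\in N_j\}$. By normality, $B_j\subset C$ is a $G$-extension, and it is amenable because $G$ is. Choosing coset representatives shows that $B_{j-1}\subset B_j$ is an $N_j/N_{j-1}$-extension. Let $j$ be the least index for which $B_j$ is not homogeneous. Starting from $B_0=B$ and applying Lemma \ref{lem: layer} $j$ times, we find that $B_j$ has finite nuclear dimension. Now apply Theorem \ref{thm: main} to $B_j\subset C$.
\end{proof}

\begin{cor}\label{cor: B}
Let $G$ be elementary amenable of finite Hirsch length, and let $B$ be separable and unital, of finite nuclear dimension. Then every simple quotient of every twisted crossed product $B\rtimes G$ is either a matrix algebra or $\CZ$-stable, and it has nuclear dimension at most one.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm: extension} to the image of $B$, with $N=G$. A simple homogeneous $C^*$-algebra is a matrix algebra. The bound on the nuclear dimension is Theorem \ref{thm: HO}(ii).
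\end{proof}

\begin{cor}\label{cor: C}
\begin{enumerate}[label=(\roman*)]
\item Let $B$ be separable and unital, of finite nuclear dimension. Every simple crossed product $B\rtimes\Z$ is $\CZ$-stable. If $B$ satisfies the UCT, then such a crossed product is classified by its Elliott invariant.
\item If $G$ is elementary amenable of finite Hirsch length and $\sigma\in Z^2(G,\T)$, then every infinite-dimensional simple quotient of $C^*(G,\sigma)$ is $\CZ$-stable and has nuclear dimension at most one.
\end{enumerate}
\end{cor}
\begin{proof}
A crossed product by $\Z$ is infinite-dimensional, and it satisfies the UCT if the nuclear algebra $B$ does. So (i) follows from Corollary \ref{cor: B} and the classification theorem, as stated in \cite[Corollary D]{CETWW}. Part (ii) is Corollary \ref{cor: B} with $B=\C$.
\end{proof}

\section{Examples from subshifts and wreath products}\label{sec4}

We first show that the coefficient algebra in Theorem \ref{thm: main} can fail to be $\CZ$-stable, even though it has no nontrivial invariant ideals.

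\begin{eg}\label{eg: subshift}
Let $\nu$ be the $2$-adic valuation on $\Z$, with $\nu(0)=\infty$. Define $x\in\{0,1\}^{\Z^2}$ by setting $x(i,j)=1$ if and only if $\nu(i)\ge\nu(j)$. If $p,q$ are odd and $|i|,|j|<2^n$, then
\[x(2^np+i,\,2^nq+j)=x(i,j).\]
So $x$ is almost periodic, and its orbit closure $X$ is a minimal subshift. Among any $2^{n+1}$ consecutive rows of $x$, one is the indicator function of $2^n\Z$. Hence every point of $X$ has a row of least period $2^n$ for each $n$, and the horizontal shift on $X$ has no periodic points.

Let $B=C(X)\rtimes\Z$ be the crossed product by the horizontal shift. It has finite nuclear dimension \cite{HW1} and no finite-dimensional representations. The row $j=0$ of $x$ contains exactly one $1$, so $x$ is isolated in its horizontal orbit closure. Therefore $\K$ is an ideal in a quotient of $B$, and $B$ is not $\CZ$-stable.

The vertical shift induces an automorphism $\beta$ of $B$. The ideals of $B$ correspond to the closed horizontally invariant subsets of $X$, so no nontrivial ideal is $\beta$-invariant. Let $G$ be any amenable group with a cocycle action on $B$ in which some element acts as $\beta$. Every simple quotient of $B\rtimes G$ then contains $B$, and it is $\CZ$-stable by Corollary \ref{cor: A}. This holds although $B$ admits no equivariantly $\CZ$-stable action at all.
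\end{eg}

In the commutative setting of \cite{LM}, Theorem \ref{thm: extension} requires neither freeness nor a Hausdorff orbit space.

\begin{cor}
Let an amenable group $G$ act minimally on a compact metrizable space $X$ of finite dimension. Suppose that $G$ has a normal subgroup $N$ which is elementary amenable of finite Hirsch length and has an infinite orbit in $X$. Then every simple quotient of $C(X)\rtimes G$ is $\CZ$-stable.
\end{cor}
\begin{proof}
For each $k$, the set of points whose $N$-orbit has at most $k$ elements is closed and $G$-invariant. It is not all of $X$, so it is empty. Thus $N$ has no finite orbits, and $C(X)\rtimes N$ has no finite-dimensional representations. Apply Theorem \ref{thm: extension}.
\end{proof}

Corollary \ref{cor: C}(ii) applies, for instance, to the wreath products $F\wr\Z^d$ with $F$ an arbitrary finite group, to the Houghton groups, and to all countable solvable groups of finite rank. It does not extend to all metabelian groups.

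\begin{eg}\label{eg: GK}
Giol and Kerr \cite{GK} constructed a finite-dimensional compact metrizable space $Y$ and an infinite minimal subshift $X\subset Y^\Z$ such that $C(X)\rtimes\Z$ is not $\CZ$-stable. Embed $Y$ in a torus $\T^d$. Then $C(X)\rtimes\Z$ is a simple quotient of
\[C((\T^d)^\Z)\rtimes\Z\cong C^*(\Z^d\wr\Z).\]
So finite Hirsch length cannot be omitted from Theorem \ref{thm: B} or Theorem \ref{thm: C}(ii). Taking $B=\C$, we see that the condition on representations cannot be omitted from Theorem \ref{thm: A}(i). Taking $B=C(X)\rtimes\Z$ and the trivial group, we see that finite nuclear dimension cannot be replaced by nuclearity.
\end{eg}

\begin{thebibliography}{99}
\small
\bibitem{AD} C. Anantharaman-Delaroche, \emph{Syst\`emes dynamiques non commutatifs et moyennabilit\'e}, Math. Ann. 279 (1987).
\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. 45 (1982).
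\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. 224 (2021).
\bibitem{EM} C. Eckhardt and P. McKenney, \emph{Finitely generated nilpotent group $C^*$-algebras have finite nuclear dimension}, J. Reine Angew. Math. 738 (2018).
\bibitem{EW} C. Eckhardt and J. Wu, \emph{Nuclear dimension and virtually polycyclic groups}, arXiv:2408.07223.
\bibitem{ELNW} G. A. Elliott, C. G. Li, Z. Niu and Q. Wang, \emph{Weak tracial approximation and a weak Rokhlin property for $C^*$-dynamical systems}, arXiv:2610.37558.
\bibitem{Ga} E. Gardella, \emph{Equivariant $\CZ$-stability for amenable actions}, arXiv:2611.00995.
\bibitem{GGGKN} E. Gardella, S. Geffen, R. Gesing, G. Kopsacheilis and P. Naryshkin, \emph{Essential freeness, allostery and $\CZ$-stability of crossed products}, arXiv:2405.04343.
\bibitem{GGNV} E. Gardella, S. Geffen, P. Naryshkin and A. Vaccaro, \emph{Dynamical comparison and $\CZ$-stability for crossed products of simple $C^*$-algebras}, Adv. Math. 438 (2024).
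\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).
\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.
\bibitem{Ha} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).
\bibitem{HL} J. A. Hillman and P. A. Linnell, \emph{Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable}, J. Austral. Math. Soc. Ser. A 52 (1992).
\bibitem{HO} I. Hirshberg and J. Orovitz, \emph{Tracially $\CZ$-absorbing $C^*$-algebras}, J. Funct. Anal. 265 (2013).
\bibitem{HWZ} I. Hirshberg, W. Winter and J. Zacharias, \emph{Rokhlin dimension and $C^*$-dynamics}, Comm. Math. Phys. 335 (2015).
\bibitem{HW1} I. Hirshberg and J. Wu, \emph{The nuclear dimension of $C^*$-algebras associated to homeomorphisms}, Adv. Math. 304 (2017).
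\bibitem{HW2} I. Hirshberg and J. Wu, \emph{Long thin covers and nuclear dimension}, arXiv:2308.12943.
\bibitem{Kas} G. G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).
\bibitem{KN} D. Kerr and P. Naryshkin, \emph{Elementary amenability and almost finiteness}, arXiv:2107.05273.
\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).
\bibitem{LM} K. Li and X. Ma, \emph{Non-free almost finite actions for locally finite-by-virtually $\Z$ groups}, arXiv:2311.00649.
\bibitem{Na} P. Naryshkin, \emph{Group extensions preserve almost finiteness}, J. Funct. Anal. 286 (2024).
\bibitem{OA1} OpenAI, \emph{Equivariant Jiang--Su stability for amenable actions in the unital stably finite case}, preprint, October 5, 2026, \url{github.com/openai/math}.
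\bibitem{OA2} OpenAI, \emph{The Kirchberg--R\o rdam character criterion}, preprint, September 25, 2026, \url{github.com/openai/math}.
\bibitem{OPR} E. Ortega, F. Perera and M. R\o rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a $C^*$-algebra}, Int. Math. Res. Not. (2012).
\bibitem{OS} N. Ozawa and Y. Suzuki, \emph{On characterizations of amenable $C^*$-dynamical systems and new examples}, Selecta Math. 27 (2021).
\bibitem{PR} J. A. Packer and I. Raeburn, \emph{Twisted crossed products of $C^*$-algebras}, Math. Proc. Cambridge Philos. Soc. 106 (1989).
\bibitem{Ro} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. 4 (2011).
\bibitem{RT} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\CZ$-stability of non-simple $C^*$-algebras}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{Sz1} G. Szab\'o, \emph{Equivariant Kirchberg--Phillips-type absorption for amenable group actions}, Comm. Math. Phys. 361 (2018).
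\bibitem{Sz2} G. Szab\'o, \emph{Strongly self-absorbing $C^*$-dynamical systems}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem{SW} G. Szab\'o and L. Wouters, \emph{Equivariant property Gamma and the tracial local-to-global principle for $C^*$-dynamics}, arXiv:2301.12846.
\bibitem{SWZ} G. Szab\'o, J. Wu and J. Zacharias, \emph{Rokhlin dimension for actions of residually finite groups}, Ergodic Theory Dynam. Systems 39 (2019).
\bibitem{TW} A. S. Toms and W. Winter, \emph{Minimal dynamics and $K$-theoretic rigidity: Elliott's conjecture}, Geom. Funct. Anal. 23 (2013).
\bibitem{Wi1} W. Winter, \emph{Decomposition rank of subhomogeneous $C^*$-algebras}, Proc. London Math. Soc. 89 (2004).
\bibitem{Wi2} W. Winter, \emph{Nuclear dimension and $\CZ$-stability of pure $C^*$-algebras}, Invent. Math. 187 (2012).
\bibitem{WZ0} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009).
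\bibitem{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. 224 (2010).
\end{thebibliography}

\end{document}
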